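\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[theo]{Remark}
\numberwithin{equation}{section}

\newcommand\Br{\mathrm{Br}}
\newcommand\Pic{\mathrm{Pic}}
\newcommand\NS{\mathrm{NS}}
\newcommand\CH{\mathrm{CH}}
\newcommand\Gal{\mathrm{Gal}}
\newcommand\Hom{\mathrm{Hom}}
\newcommand\Aut{\mathrm{Aut}}
\newcommand\Frob{\mathrm{Frob}}
\renewcommand\H{\mathrm{H}}
\renewcommand\P{\mathbb{P}}
\newcommand\Z{\mathbb{Z}}
\newcommand\Q{\mathbb{Q}}
\newcommand\C{\mathbb{C}}
\newcommand\F{\mathbb{F}}
\newcommand\A{\mathbf{A}}
\newcommand\cO{\mathcal{O}}
\newcommand\cB{\mathcal{B}}
\newcommand\cY{\mathcal{Y}}
\newcommand\cZ{\mathcal{Z}}
\newcommand\fB{\mathfrak{B}}
\newcommand\Ga{\Gamma}
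\newcommand\e{\varepsilon}

\title{A Noether--Lefschetz theorem for Brauer groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove that almost all hyperplane sections of a smooth projective threefold over a number field have the same Brauer group as the threefold. In particular, almost all surfaces of any given degree in $\P^3$ have trivial Brauer group. We also extend Harari's specialisation theorem, for a set of fibres of density one, to all families of K3 surfaces over a rational base and to many other families of positive geometric genus. As applications, we show that Skorobogatov's conjecture for K3 surfaces implies Colliot-Th\'el\`ene's conjecture for anticanonically embedded Fano threefolds, and that the local-to-global conjecture for zero-cycles on surfaces implies the conjecture on zero-cycles of degree one in all higher dimensions.
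\end{abstract}

\section{Introduction}

Let $k$ be a number field with algebraic closure $\bar k\subset\C$ and absolute Galois group $\Ga_k$. We call a variety \emph{nice} if it is smooth, projective and geometrically integral. Consider a nice variety $Y\subset\P^N_k$, a smooth hyperplane section $X\subset Y$, and the restriction map
\begin{equation}\label{res}
\Br(Y)\longrightarrow\Br(X).
\end{equation}
When $\dim Y\geq4$, the Lefschetz hyperplane theorems imply that (\ref{res}) is an isomorphism. For complete intersections this is proved in Colliot-Th\'el\`ene's appendix to \cite{PV}. When $\dim Y=3$, the statement fails. For example, a smooth surface of degree at least $4$ in $\P^3$ has infinite Brauer group over $\bar k$, and many such surfaces carry non-constant classes over $k$. Our first result says that over a number field these failures are exceptional.

We order the points of $\P^N(k)$ by height, and say that a property holds for \emph{almost all} points if it holds outside a set of density zero. Hyperplanes are counted as points of the dual projective space.

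\begin{theo}\label{main}
Let $Y\subset\P^N_k$ be a nice threefold over a number field $k$. For almost all hyperplane sections $X\subset Y$ defined over $k$, the map $\Br(Y)\to\Br(X)$ is an isomorphism.
\end{theo}

There is no assumption on $Y$ or on the embedding. In particular, $\Br(Y)$ can be infinite modulo the subgroup $\Br_0(Y)$ of classes coming from $\Br(k)$. Applying the theorem to the Veronese embeddings of $\P^3_k$ gives the following statement.

\begin{cor}\label{P3}
Let $d\geq1$. For almost all surfaces $X\subset\P^3_k$ of degree $d$, the map $\Br(k)\to\Br(X)$ is an isomorphism. In particular, $X(\A_k)^{\Br}=X(\A_k)$.
\end{cor}

A positive proportion of these surfaces have points everywhere locally, by \cite[Thm.~3.6]{PV} and \cite[Thm.~1.3]{BBL}. For cubic surfaces the generic vanishing of the Brauer--Manin obstruction is due to Poonen and Voloch \cite[Prop.~3.4]{PV}. In that case there are no transcendental classes. To our knowledge, Corollary \ref{P3} is new for every $d\geq4$. For $d=4$ the group $\Br(X)/\Br_0(X)$ is finite by a theorem of Skorobogatov and Zarhin \cite{SZ}. Triviality results were available for isotrivial families: see \cite{GLN} for almost all diagonal K3 surfaces of degree 2 over $\Q$, and \cite[Thm.~1.7]{GS} for the generic diagonal surface over a function field.

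\subsubsection*{Specialisation}

Let $B\subset\P^N_k$ be a dense open subset, where $N\geq1$, and let $K=k(B)$. Let $\mathcal X\to B$ be a smooth projective morphism with geometrically integral fibres. We write $X_\eta$ for the generic fibre, $X_b$ for the fibre at $b\in B(k)$, and $X_{\bar\eta}$, $X_{\bar b}$ for the corresponding geometric fibres. Assume that $\Pic(X_{\bar\eta})$ is torsion-free. Then there is a specialisation map
\[
\mathrm{sp}_b\colon\Br(X_\eta)/\Br_0(X_\eta)\longrightarrow\Br(X_b)/\Br_0(X_b),
\]
whose source is naturally a subgroup of
\[
\fB(X_\eta)=\mathrm{Coker}\big[\Pic(X_{\bar\eta})^{\Ga_K}\otimes\Q/\Z\to\H^2(X_{\bar\eta},\Q/\Z(1))^{\Ga_K}\big],
\]
see \S\ref{spec}. For a prime $\ell$ consider the free $\Z_\ell$-module
\[
T_\ell=\H^2(X_{\bar\eta},\Z_\ell(1))/(\Pic(X_{\bar\eta})\otimes\Z_\ell).
\]

\begin{theo}\label{harari}
In this situation assume that one of the following conditions holds:

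\textup{(a)} for some prime $\ell$, some element of $\Ga_K$ fixes no non-zero vector of $T_\ell$;

\textup{(b)} $X_\eta$ is a K3 surface.

\noindent Then for almost all $b\in B(k)$ the map $\mathrm{sp}_b$ extends to an isomorphism
\[
\fB(X_\eta)\stackrel{\sim}{\longrightarrow}\Br(X_b)/\Br_0(X_b).
\]
If $N=1$ or $X_\eta(K)\neq\emptyset$, then $\mathrm{sp}_b$ itself is an isomorphism for almost all $b$.
\end{theo}

For $N=1$ and $\H^2(X_\eta,\cO)=0$, Harari proved that $\mathrm{sp}_b$ is an isomorphism on a Hilbert subset, see \cite[\S3]{Har94}, \cite[Thm.~2.3.1]{Har97} and \cite[Prop.~4.1]{HW}. His theorem is a basic tool of the fibration method. It is the case $T_\ell=0$, in which (a) is automatic. For families with $T_\ell\neq0$, the $\ell$-primary torsion for one fixed prime $\ell$ was studied by Cadoret and Charles \cite{CC}. The difficulty is to treat all primes at once, because an infinite union of thin sets need not have density zero.

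\begin{rem}
(1) Some hypothesis is needed in the last sentence of Theorem \ref{harari}. For the three-parameter family of diagonal quartics, $\Br(X_\eta)=\Br(K)$, whereas almost all fibres have a non-constant class of order 2 \cite[Cor.~1.6, Thm.~1.7]{GS}.

(2) Condition (a) fails, for instance, when $T_\ell$ has odd rank and $\Ga_K$ acts with determinant $1$. We do not know whether the conclusion holds for all such families. We also do not claim that the exceptional sets in Theorems \ref{main} and \ref{harari} are thin.
\end{rem}

\subsubsection*{Local-to-global conjectures}

Colliot-Th\'el\`ene conjectured that $Y(k)$ is dense in $Y(\A_k)^{\Br}$ for every nice rationally connected variety $Y$ \cite{CT03}. Skorobogatov conjectured the same for K3 surfaces \cite{Sko}. By Corollary \ref{P3}, the second conjecture implies that almost all quartic surfaces satisfy the Hasse principle and weak approximation. It also implies a part of the first conjecture.

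\begin{theo}\label{fano}
Suppose that $X(k)$ is dense in $X(\A_k)^{\Br}$ for every K3 surface $X$ over $k$. Then $Y(k)$ is dense in $Y(\A_k)^{\Br}$ for every nice threefold $Y$ over $k$ whose anticanonical bundle is very ample.
\end{theo}

This covers all smooth cubic and quartic threefolds. Taking products with $\P^1_k$, it also covers del Pezzo surfaces of degree at least $3$.

For zero-cycles there is a conjecture with no geometric restriction. It goes back to Colliot-Th\'el\`ene and Sansuc \cite{CTSa} and to Kato and Saito \cite{KS}, and we use the formulation in \cite{Wit}. For a nice variety $Z$ it predicts the exactness of
\[
\widehat{\CH_0(Z)}\longrightarrow\prod_v\widehat{\CH'_0(Z_{k_v})}\longrightarrow\Hom(\Br(Z),\Q/\Z).\tag{E}
\]
Here $\widehat M=\varprojlim M/n$. The group $\CH'_0$ is $\CH_0$ at a finite place, and is $\CH_0$ modulo norms from $\bar k_v$ at an infinite place.

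\begin{theo}\label{cycles}
Suppose that \textup{(E)} is exact for all nice surfaces over $k$. Let $Y$ be a nice variety over $k$ of dimension at least $2$. If $Y$ has a family of local zero-cycles of degree $1$ orthogonal to $\Br(Y)$, then $Y$ has a zero-cycle of degree $1$.
\end{theo}

\subsubsection*{Outline of paper}

In \S\ref{primes} we show that one monodromy element without fixed vectors is enough to control all large primes simultaneously. In \S\ref{sections} we construct such an element for hyperplane sections. We treat the remaining primes by an integral computation with vanishing cycles, and deduce Theorem \ref{main}. Theorem \ref{harari} is proved in \S\ref{spec}, where the case of K3 surfaces uses results of Zywina and of Orr and Skorobogatov. Theorems \ref{fano} and \ref{cycles} are proved in \S\ref{appl}.

\section{Reduction to finitely many primes}\label{primes}

We use two facts about densities, see \cite[\S3]{BBL}. The second is a form of Ekedahl's sieve \cite{Eke}.

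\medskip

(D1) For finite places $v_1,\ldots,v_r$, the reductions of the points of $\P^N(k)$ are equidistributed in $\prod_i\P^N(\F_{v_i})$.

(D2) Let $\cZ\subset\P^N_{\cO_k}$ be a closed subscheme whose generic fibre has codimension at least $2$. For every place $v$ let $\Omega_v\subset\P^N(k_v)$ be non-empty and open. Suppose that for all but finitely many $v$ the set $\Omega_v$ contains every point whose reduction is not in $\cZ$. Then the points of $\P^N(k)$ lying in all $\Omega_v$ form a set of positive lower density.

\medskip

Let $B\subset\P^N_k$ be a dense open subset, and let $\Pi=\pi_1(B)$. A point $b\in B(k)$ defines a homomorphism $\Ga_k\to\Pi$ up to conjugation. We denote its image by $\Pi_b$. For a smooth projective family over $B$, smooth and proper base change identifies the \'etale cohomology of $X_{\bar\eta}$ with that of $X_{\bar b}$, so that $\Ga_k$ acts through $\Pi_b$.

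A single prime is handled by the following version of Hilbert's irreducibility theorem, due to Serre and Terasoma \cite{Ter}.

\begin{lem}\label{hit}
Let $\rho$ be a continuous homomorphism from $\Pi$ to a compact $\ell$-adic Lie group, for example to a finite group. Then $\rho(\Pi_b)=\rho(\Pi)$ for almost all $b\in B(k)$.
\end{lem}

\begin{proof}
The exceptional set is thin \cite[\S10.6]{Ser}, so it has density zero \cite[\S13.1]{Ser}.
\end{proof}

Let $W=(W_\ell)$ be a collection of free $\Z_\ell$-modules of finite rank with continuous action of $\Pi$, indexed by all primes $\ell$. We are interested in the following property.

\begin{quote}
(F) For every $\e>0$ there is a finite set of primes $\Sigma$ such that the set of $b\in B(k)$ with $(W_\ell/\ell)^{\Pi_b}\neq0$ for some $\ell\notin\Sigma$ has upper density less than $\e$.
\end{quote}

We call $W$ \emph{compatible} if there is an open subscheme $\cB\subset\P^N_{\cO_k}$ with generic fibre $B$ which has two properties. First, $\Pi$ acts on $W_\ell$ through $\pi_1(\cB[1/\ell])$. Second, for every closed point $x\in\cB$ the determinant
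\[
P(x)=\det(1-\Frob_x\,|\,W_\ell)
\]
is a rational number independent of the prime $\ell\neq\mathrm{char}\,\kappa(x)$.

The next proposition is an averaged form of the familiar way of bounding the torsion of an abelian variety by reducing it modulo a prime.

\begin{prop}\label{frob}
Let $W$ be compatible. Suppose that for some prime $\ell_0$ and some $g\in\Pi$ we have $\det(1-g\,|\,W_{\ell_0})\neq0$. Then $W$ satisfies \textup{(F)}.
\end{prop}

\begin{proof}
\emph{Step} 1. We find $c>0$ and infinitely many places $v$ such that at least $c|\P^N(\F_v)|$ points $x\in\cB(\F_v)$ satisfy $P(x)\neq0$.

Choose $n$ such that $\ell_0^n$ does not divide $\det(1-g\,|\,W_{\ell_0})$. Let $G$ be the image of $\Pi$ in $\Aut(W_{\ell_0}/\ell_0^n)$, and let $\mathcal C\to\cB[1/\ell_0]$ be the corresponding Galois \'etale cover. If $\Frob_x$ is conjugate to $g$ in $G$, then $P(x)\neq0$. The points $x\in\cB(\F_v)$ with this property are the images of the $\F_v$-points of the twist of $\mathcal C_{\F_v}$ by $g$.

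Let $k'$ be the field of constants of $\mathcal C_k$. Then $\Gal(k'/k)$ is a quotient of $G$, and it permutes the geometric components of $\mathcal C_k$ simply transitively. These components remain irreducible modulo all but finitely many places. By Chebotarev's theorem there are infinitely many $v$ whose Frobenius class in $\Gal(k'/k)$ contains the image of $g$. For all but finitely many of them the twist has a geometrically irreducible component defined over $\F_v$.

By the Lang--Weil estimate this component has $|\F_v|^N(1+O(|\F_v|^{-1/2}))$ points, with implied constant independent of $v$. The twist has degree $|G|$ over $\cB_{\F_v}$. Hence we can take $c=1/(2|G|)$.

\medskip

\emph{Step} 2. Choose $r$ with $(1-c)^r<\e$, and choose distinct places $v_1,\ldots,v_r$ as in Step 1. Let $\Sigma$ consist of their residue characteristics and of the primes dividing the numerators of the non-zero numbers $P(x)$, where $x\in\cB(\F_{v_i})$ and $1\leq i\leq r$. This set is finite.

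By (D1), outside a set of density less than $\e$, a point $b\in B(k)$ reduces modulo some $v_i$ to a point $x\in\cB(\F_{v_i})$ with $P(x)\neq0$. Since $\cB$ is open, $b$ extends to an $\cO_{v_i}$-point of $\cB$. So for $\ell\notin\Sigma$ the image of $\Pi_b$ in $\pi_1(\cB[1/\ell])$ contains a conjugate of $\Frob_x$. As $P(x)$ is an $\ell$-adic unit, this element fixes no non-zero vector of $W_\ell/\ell$.
\end{proof}

\section{Hyperplane sections}\label{sections}

In this section $Y\subset\P^N_k$ is a nice threefold, $B$ is the open subset of the dual projective space parametrising the hyperplanes transversal to $Y$, and $X_b$ is the section corresponding to $b\in B$. We write $\Lambda=\Q/\Z(1)$. For a smooth variety $Z$ in characteristic zero the Kummer sequence gives an exact sequence
\begin{equation}\label{kummer}
0\to\Pic(Z)\otimes\Q/\Z\to\H^2(Z,\Lambda)\to\Br(Z)\to0.
\end{equation}
We control the Brauer group through the invariants of $\H^2$ with torsion coefficients, which can be computed topologically. For isotrivial varieties over function fields this technique is used in \cite[\S5]{GS}.

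\begin{lem}\label{top}
Let $s\in B(\C)$, let $X=X_s$, and let $\pi=\pi_1(B(\C),s)$.

\textup{(i)} Every $\pi$-invariant element of $\H^2(X,\Q/\Z)$ comes from $\H^2(Y_\C,\Q/\Z)$.

\textup{(ii)} Some element of $\pi$ fixes no non-zero vector of $\H^2(X,\Q)/\H^2(Y_\C,\Q)$.
\end{lem}

\begin{proof}
We can assume that $s$ lies in a Lefschetz pencil. We use the following classical facts, see \cite{Lam}. The map $\H_2(X,\Z)\to\H_2(Y_\C,\Z)$ is surjective, and its kernel $V$ is generated by the vanishing cycles $\delta_1,\ldots,\delta_m$, where $m\geq0$. We have $(\delta_i.\delta_i)=-2$, and the image of $\pi$ in $\Aut(\H_2(X,\Z))$ contains the reflections
\[
r_i(y)=y+(y.\delta_i)\delta_i.
\]
By the hard Lefschetz theorem the intersection form is non-degenerate on $V\otimes\Q$.

(i) We have $\H^2(X,\Q/\Z)=\Hom(\H_2(X,\Z),\Q/\Z)$, and similarly for $Y_\C$. An invariant homomorphism $\varphi$ satisfies $(y.\delta_i)\varphi(\delta_i)=0$ for all $y$ and $i$. Since $-2$ is squarefree, $\delta_i$ is a primitive vector of the unimodular lattice $\H_2(X,\Z)/\mathrm{tors}$. Hence $(y.\delta_i)=1$ for some $y$, so $\varphi(\delta_i)=0$. Thus $\varphi$ vanishes on $V$ and factors through $\H_2(Y_\C,\Z)$.

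(ii) The quotient in question is dual to $V\otimes\Q$, so it suffices to find an element of $\pi$ without eigenvalue $1$ on $V\otimes\Q$. We argue as for a Coxeter element. After renumbering, $\delta_1,\ldots,\delta_n$ is a basis of $V\otimes\Q$. Suppose that $r_1\cdots r_n(y)=y$ for some $y\in V\otimes\Q$. Then
\[
r_2\cdots r_n(y)-y=r_1(y)-y=(y.\delta_1)\delta_1.
\]
The left-hand side is in the span of $\delta_2,\ldots,\delta_n$, so both sides are zero. By induction $(y.\delta_i)=0$ for $i=1,\ldots,n$, hence $y=0$.
\end{proof}

\begin{prop}\label{inv}
For almost all $b\in B(k)$ the following statements hold.

\textup{(i)} $\H^2(X_{\bar b},\Lambda)^{\Ga_k}$ is contained in the image of $\H^2(Y_{\bar k},\Lambda)$.

\textup{(ii)} For some prime $\ell$ the quotient $\H^2(X_{\bar b},\Q_\ell(1))/\H^2(Y_{\bar k},\Q_\ell(1))$ has no non-zero $\Ga_k$-invariant elements.
\end{prop}

\begin{proof}
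Let $W_\ell$ be the cokernel of $\H^2(Y_{\bar k},\Z_\ell(1))\to\H^2(X_{\bar\eta},\Z_\ell(1))$ modulo torsion. Spread out $Y$ and the family of its sections to smooth projective schemes over some $\cB$. Restriction is injective on $\H^2$ with $\Q_\ell$-coefficients. So the characteristic polynomial of $\Frob_x$ on $W_\ell$ is the ratio of the characteristic polynomials on $\H^2(-,\Q_\ell(1))$ of two smooth projective varieties over $\kappa(x)$. By \cite[Thm.~1.6]{Del74} it has rational coefficients independent of $\ell$. Thus $W$ is compatible. By Lemma \ref{top} (ii) and Proposition \ref{frob}, it satisfies (F).

Fix $\e>0$ and take $\Sigma$ as in (F). Enlarge $\Sigma$ by the primes dividing the order of the torsion in $\H^*(X_s,\Z)$, in $\H^*(Y_\C,\Z)$, and in the cokernel of restriction on $\H^2$. For $\ell\notin\Sigma$ we then have an exact sequence
\[
\H^2(Y_{\bar k},\Q_\ell/\Z_\ell(1))\to\H^2(X_{\bar\eta},\Q_\ell/\Z_\ell(1))\to W_\ell\otimes\Q_\ell/\Z_\ell\to0.
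\]
The $\ell$-torsion subgroup of the last term is $W_\ell/\ell$. So, for $b$ outside a set of upper density less than $\e$, the last term has no non-zero $\Pi_b$-invariants for any $\ell\notin\Sigma$. For these $b$ we obtain (ii), as well as the $\ell$-primary part of (i) for all $\ell\notin\Sigma$.

Now let $\ell\in\Sigma$. By Lemma \ref{hit}, for almost all $b$ every $\Pi_b$-invariant element of $\H^2(X_{\bar\eta},\Q_\ell/\Z_\ell(1))$ is $\Pi$-invariant. Such an element comes from $Y_{\bar k}$ by Lemma \ref{top} (i). Since $\Sigma$ is finite, (i) and (ii) hold outside a set of upper density less than $\e$. As $\e$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Let $X=X_b$, where $b$ is as in Proposition \ref{inv}.

\medskip

\emph{Step} 1. We claim that $\H^2(Y,\Lambda)\to\H^2(X,\Lambda)$ is an isomorphism.

Let $j\colon U\to Y$ be the inclusion of the complement to $X$. The variety $U$ is smooth and affine of dimension $3$. By Artin vanishing and Poincar\'e duality we have
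\begin{equation}\label{artin}
\H^i(Y_{\bar k},j_!\Lambda)=\H^i_c(U_{\bar k},\Lambda)=0\quad\text{for } i<\dim Y.
\end{equation}
The Hochschild--Serre spectral sequence then shows that $\H^2(Y,j_!\Lambda)=0$, and that $\H^3(Y,j_!\Lambda)\to\H^3(Y_{\bar k},j_!\Lambda)$ is injective. Thus we have an exact sequence
\[
0\to\H^2(Y,\Lambda)\to\H^2(X,\Lambda)\stackrel{\partial}{\longrightarrow}\H^3(Y,j_!\Lambda),
\]
which maps to the similar sequence over $\bar k$. The image of $\xi\in\H^2(X,\Lambda)$ in $\H^2(X_{\bar k},\Lambda)$ is $\Ga_k$-invariant, so it comes from $Y_{\bar k}$ by Proposition \ref{inv} (i). Hence $\partial(\xi)$ vanishes over $\bar k$, and therefore $\partial(\xi)=0$. This proves the claim.

\medskip

\emph{Step} 2. We claim that $\Pic(Y)\otimes\Q\to\Pic(X)\otimes\Q$ is surjective.

For $Z=X$ and $Z=Y$ there is an exact sequence
\[
0\to(\Pic^0(Z_{\bar k})\otimes\Q)^{\Ga_k}\to\Pic(Z)\otimes\Q\to(\NS(Z_{\bar k})\otimes\Q)^{\Ga_k}\to0.
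\]
By the weak Lefschetz theorem, restriction is an isogeny of Picard varieties, so it is bijective on the left-hand terms.

Let $\lambda\in(\NS(X_{\bar k})\otimes\Q)^{\Ga_k}$. By Proposition \ref{inv} (ii) its $\ell$-adic class comes from $Y_{\bar k}$. Hence its Betti class comes from $\H^2(Y_\C,\Q)$. Restriction is an injective morphism of Hodge structures, so this class on $Y_\C$ has type $(1,1)$. By the Lefschetz theorem on $(1,1)$-classes, $\lambda$ comes from an element of $\NS(Y_{\bar k})\otimes\Q$. This element is unique, hence $\Ga_k$-invariant. The claim follows.

\medskip

\emph{Step} 3. Compare the sequences (\ref{kummer}) for $Y$ and $X$. Restriction is surjective on the first terms by Step 2, and bijective on the middle terms by Step 1. Hence it is bijective on the Brauer groups.
\end{proof}

\begin{rem}\label{high}
If $\dim Y\geq4$, then (\ref{artin}) gives $\H^3(Y,j_!\Lambda)=0$. So in this case (\ref{res}) is surjective for every smooth hyperplane section.
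\end{rem}

\section{Specialisation}\label{spec}

Let $Z$ be a nice variety over a field $F$ of characteristic zero such that $\Pic(Z_{\bar F})$ is torsion-free. Equivalently, $\H^1(Z_{\bar F},\Lambda)=0$. Define
\[
\fB(Z)=\mathrm{Coker}\big[\Pic(Z_{\bar F})^{\Ga_F}\otimes\Q/\Z\to\H^2(Z_{\bar F},\Lambda)^{\Ga_F}\big].
\]

\begin{lem}\label{B}
There is an exact sequence
\[
0\to\Br(Z)/\Br_0(Z)\to\fB(Z)\to\H^3(F,\Lambda)\to\H^3(Z,\Lambda).
\]
\end{lem}

\begin{proof}
Since $\H^1(Z_{\bar F},\Lambda)=0$, the Hochschild--Serre spectral sequence gives an exact sequence
\[
\Br(F)\to\H^2(Z,\Lambda)\to\H^2(Z_{\bar F},\Lambda)^{\Ga_F}\to\H^3(F,\Lambda)\to\H^3(Z,\Lambda).
\]
The cokernel of $\Pic(Z)\to\Pic(Z_{\bar F})^{\Ga_F}$ is torsion, so this map becomes surjective after tensoring with $\Q/\Z$. It remains to divide the second and third terms by the images of $\Pic(Z)\otimes\Q/\Z$, and to use (\ref{kummer}).
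\end{proof}

We return to the family in Theorem \ref{harari}. The vanishing of $\H^1(-,\Lambda)$ passes from $X_{\bar\eta}$ to every geometric fibre. We have $\H^3(k,\Lambda)=0$, so Lemma \ref{B} identifies $\Br(X_b)/\Br_0(X_b)$ with $\fB(X_b)$.

The isomorphism $\H^2(X_{\bar\eta},\Lambda)\cong\H^2(X_{\bar b},\Lambda)$ is compatible with the injective specialisation map $\Pic(X_{\bar\eta})\to\Pic(X_{\bar b})$. Thus it induces a map
\begin{equation}\label{spB}
\fB(X_\eta)\longrightarrow\fB(X_b)=\Br(X_b)/\Br_0(X_b).
\end{equation}
We define $\mathrm{sp}_b$ as the restriction of (\ref{spB}) to $\Br(X_\eta)/\Br_0(X_\eta)$. If a Brauer class extends to $\mathcal X$ over a neighbourhood of $b$, then by (\ref{kummer}) the map $\mathrm{sp}_b$ sends it to its restriction to $X_b$. So this agrees with Harari's definition.

\begin{prop}\label{Fsp}
If $T=(T_\ell)$ satisfies \textup{(F)}, then $(\ref{spB})$ is an isomorphism for almost all $b\in B(k)$.
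\end{prop}

\begin{proof}
Fix $\e>0$ and take $\Sigma$ as in (F). Enlarge $\Sigma$ so that $\H^3(X_{\bar\eta},\Z_\ell)$ is torsion-free for $\ell\notin\Sigma$. The group $\Pi$ acts on $\Pic(X_{\bar\eta})$ through a finite quotient. By (F) and Lemma \ref{hit}, all $b$ outside a set of upper density less than $\e$ have the following properties:

(1) $(T_\ell/\ell)^{\Pi_b}=0$ for all $\ell\notin\Sigma$;

(2) $\Pi_b$ and $\Pi$ have the same image in $\Aut(\Pic(X_{\bar\eta}))$, and the same image in $\Aut(\H^2(X_{\bar\eta},\Q_\ell/\Z_\ell(1)))$ for each $\ell\in\Sigma$.

\noindent For $\ell\notin\Sigma$ there is an exact sequence
\[
0\to\Pic(X_{\bar\eta})\otimes\Q_\ell/\Z_\ell\to\H^2(X_{\bar\eta},\Q_\ell/\Z_\ell(1))\to T_\ell\otimes\Q_\ell/\Z_\ell\to0.
\]
By (1), a $\Pi_b$-invariant element of the middle term lies in the first term. By (2) it is then $\Pi$-invariant. Using (2) for the primes in $\Sigma$ as well, we obtain
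\[
\H^2(X_{\bar b},\Lambda)^{\Ga_k}=\H^2(X_{\bar\eta},\Lambda)^{\Pi}.
\]

Choose $\ell\notin\Sigma$. The module $(\Pic(X_{\bar b})/\Pic(X_{\bar\eta}))\otimes\Z_\ell$ embeds into $T_\ell$, and $T_\ell^{\Pi_b}=0$ by (1). Hence every element of $\Pic(X_{\bar b})^{\Ga_k}$ has a non-zero multiple in $\Pic(X_{\bar\eta})^{\Pi_b}=\Pic(X_{\bar\eta})^\Pi$. So the groups $\Pic(X_{\bar b})^{\Ga_k}\otimes\Q/\Z$ and $\Pic(X_{\bar\eta})^\Pi\otimes\Q/\Z$ have the same image in cohomology, and (\ref{spB}) is an isomorphism. As $\e$ is arbitrary, we are done.
\end{proof}

\begin{prop}\label{K3}
If $X_\eta$ is a K3 surface, then $T$ satisfies \textup{(F)}.
\end{prop}

\begin{proof}
Choose an embedding $\bar K\subset\C$ over $\bar k$. It defines a point $s\in B(\C)$ with $\Pic(X_s)=\Pic(X_{\bar\eta})$. Put $\pi=\pi_1(B(\C),s)$ and $T_\Z=\H^2(X_s,\Z(1))/\Pic(X_s)$, so that $T_\ell=T_\Z\otimes\Z_\ell$.

The Hodge structure $T_\Z\otimes\Q$ is irreducible \cite[Ch.~3]{Huy}. By the theorem of the fixed part \cite[\S4.1]{Del71}, the invariants of a subgroup of finite index of $\pi$ form a Hodge substructure. Hence there are two cases.

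\medskip

\emph{Case} 1: $\pi$ acts on $T_\Z$ through a finite group. Then it also acts on $\H^2(X_s,\Z)$ through a finite group, so the variation of Hodge structure becomes constant on a finite cover of $B(\C)$. By the Torelli theorem all complex fibres are isomorphic. Thus the surfaces $X_b$, for $b\in B(k)$, are $\bar k/k$-forms of a single K3 surface over $k$.

Moreover, $\Pic(X_{\bar b})/\Pic(X_{\bar\eta})$ is finite. It is zero because every $T_\ell$ is torsion-free, so $T_\ell/\ell\cong\Br(X_{\bar b})[\ell]$. Orr and Skorobogatov proved that $|\Br(Z_{\bar k})^{\Ga_k}|$ is bounded as $Z$ ranges over the $\bar k/k$-forms of a fixed K3 surface \cite[Thm.~C]{OS}. This gives (F).

\medskip

\emph{Case} 2: no subgroup of finite index of $\pi$ fixes a non-zero vector of $T_\Z$. We use the Kuga--Satake construction in families \cite{Del72,Riz,MP}. It gives a connected finite \'etale cover $B'\to B$ and an abelian scheme $A'\to B'$ with the following property. For every $\ell$, the primitive part of $\H^2(X_{\bar\eta},\Q_\ell(1))$ with respect to a polarisation embeds $\pi_1(B')$-equivariantly into the endomorphism algebra of the rational $\ell$-adic Tate module of $A'$.

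Let $A\to B$ be the Weil restriction of $A'$, and let $R\subset\Pi$ be the kernel of the action on the full Tate module of $A$. This module is induced from that of $A'$. So $R$ is contained in $\pi_1(B')$ and acts trivially on the Tate module of $A'$, hence on every $T_\ell$.

Zywina's theorem \cite[Thm.~1.1]{Zyw} applies to any abelian scheme of positive relative dimension over a dense open subset of $\P^N_k$. It gives a constant $C$ such that $[\Pi:\Pi_bR]\leq C$ for almost all $b\in B(k)$. Let $\pi'$ be the intersection of all subgroups of $\pi$ of index at most $C$. Since $\pi$ is finitely generated, $\pi'$ has finite index and has finitely many generators $\gamma_1,\ldots,\gamma_m$. For almost all $b$ the image of $\pi'$ in $\Pi$ lies in $\Pi_bR$, so
\[
(T_\ell/\ell)^{\Pi_b}\subset(T_\Z/\ell)^{\pi'}\quad\text{for all }\ell.
\]
The map $T_\Z\to T_\Z^m$ sending $y$ to $(\gamma_iy-y)_i$ is injective. Hence it is injective modulo all but finitely many primes $\ell$, and for these primes $(T_\Z/\ell)^{\pi'}=0$. This gives (F).
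\end{proof}

\begin{proof}[Proof of Theorem \ref{harari}]
The characteristic polynomial of $\Frob_x$ on $T_\ell$ is the ratio of those on $\H^2(X_{\bar\eta},\Q_\ell(1))$ and on $\Pic(X_{\bar\eta})\otimes\Q$. So $T$ is compatible, by \cite[Thm.~1.6]{Del74}. It satisfies (F) by Proposition \ref{frob} in case (a), and by Proposition \ref{K3} in case (b). The first statement now follows from Proposition \ref{Fsp}.

If $N=1$, then $\H^3(K,\Lambda)=0$, see the proof of \cite[Prop.~4.1]{HW}. If $X_\eta(K)\neq\emptyset$, then $\H^3(K,\Lambda)\to\H^3(X_\eta,\Lambda)$ is injective. In both cases Lemma \ref{B} gives $\Br(X_\eta)/\Br_0(X_\eta)=\fB(X_\eta)$.
\end{proof}

\section{Rational points and zero-cycles}\label{appl}

We need to choose hyperplane sections with conditions at all places. The following lemma allows us to apply (D2).

\begin{lem}\label{bad}
Let $Y\subset\P^N_k$ be a nice variety of dimension at least $3$. There is a closed subscheme $\cZ$ of the dual projective space over $\cO_k$, with generic fibre of codimension at least $2$, such that the following holds for all but finitely many $v$. If $X_0$ is the section of the reduction $Y_0$ of $Y$ at $v$ by a hyperplane not in $\cZ$, then $X_0$ is geometrically integral, and the map $\pi_1(X_0^{\mathrm{sm}})\to\pi_1(Y_0)$ is surjective.
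\end{lem}

\begin{proof}
We discard the places where $Y$ has bad reduction. Let $\cZ$ be the locus of hyperplanes tangent to $Y$, or to its reduction, along a set of positive dimension. It is closed by semicontinuity. A Lefschetz pencil is a line disjoint from $\cZ_k$, so $\cZ_k$ has codimension at least $2$.

For a hyperplane not in $\cZ$, the scheme $X_0$ is a divisor with isolated singularities in a smooth variety of dimension at least $3$. Hence it is geometrically normal. Its inverse image in any connected finite \'etale cover of $Y_0$ is a normal ample divisor. This inverse image is therefore connected, hence integral. Both statements follow.
\end{proof}

\begin{prop}\label{dense}
Let $Y\subset\P^N_k$ be a nice threefold such that $\Br(Y)/\Br_0(Y)$ is finite. The union of the sets $X(\A_k)^{\Br}$, taken over the smooth hyperplane sections $X\subset Y$ defined over $k$, is dense in $Y(\A_k)^{\Br}$.
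\end{prop}

\begin{proof}
Let $\alpha_1,\ldots,\alpha_n\in\Br(Y)$ generate $\Br(Y)/\Br_0(Y)$. Let $\prod_vU_v$ be an open neighbourhood of a point $(P_v)\in Y(\A_k)^{\Br}$, where $U_v=Y(k_v)$ for all but finitely many $v$. The classes $\alpha_i$ vanish on $Y(k_v)$ for all but finitely many $v$. So after shrinking finitely many $U_v$ we can assume that each $\alpha_i$ is constant on each $U_v$. Then $\prod_vU_v\subset Y(\A_k)^{\Br}$.

Let $\Omega_v$ be the set of hyperplanes over $k_v$ which meet $Y$ transversally at some point of $U_v$. It is non-empty, and it is open by the implicit function theorem. By Lemma \ref{bad}, the Lang--Weil estimate and Hensel's lemma, for all but finitely many $v$ it contains every hyperplane whose reduction is not in $\cZ$.

By (D2) and Theorem \ref{main}, some hyperplane over $k$ lies in all $\Omega_v$ and cuts out a smooth surface $X$ with $\Br(Y)\cong\Br(X)$. Then $X$ has an adelic point in $\prod_vU_v$. This point is orthogonal to $\Br(Y)$, hence to $\Br(X)$.
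\end{proof}

\begin{proof}[Proof of Theorem \ref{fano}]
The variety $Y$ is Fano, so $\Pic(Y_{\bar k})$ is finitely generated and torsion-free, and $\Br(Y_{\bar k})$ is finite. Hence $\Br(Y)/\Br_0(Y)$ is finite. The smooth hyperplane sections in the anticanonical embedding are K3 surfaces. It remains to apply Proposition \ref{dense}.
\end{proof}

\subsubsection*{Zero-cycles}

In Theorem \ref{cycles} the Brauer group can be infinite modulo constants, so we work with one prime $\ell$ at a time. For a nice variety $Z$ over $k$ and a place $v$, put
\[
A_v(Z)=\Hom(\Br(Z_{k_v})\{\ell\},\Q/\Z).
\]
This is a finitely generated $\Z_\ell$-module, because $\Br(Z_{k_v})[\ell]$ is finite. The Brauer--Manin pairing attaches an element of $A_v(Z)$ to every zero-cycle on $Z_{k_v}$. Let $D_v(Z)$ be the $\Z_\ell$-submodule generated by these elements. It is covariant in $Z$. For finite $v$, restriction to $\Br(k_v)\{\ell\}$ defines a degree map $D_v(Z)\to\Z_\ell$.

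\begin{prop}\label{cut}
Let $Y$ be a nice variety over $k$ of dimension at least $3$. There is a nice divisor $X\subset Y$ such that $\Br(Y)\to\Br(X)$ is surjective and $D_v(X)\to D_v(Y)$ is surjective for every place $v$.
\end{prop}

\begin{proof}
Fix a projective embedding of $Y$ and a smooth hyperplane section, given by a linear form $h$. Let $S$ be a finite set of places containing the infinite places and those above $\ell$. We take $S$ so large that, away from $S$, the closure $\cY$ of $Y$ and its section $h=0$ are smooth with geometrically integral fibres. We shall find $X$ in the linear system $|\cO_Y(m)|$ for a suitable $m$, by defining open sets $\Omega_v$ of its $k_v$-points.

\medskip

\emph{Step} 1. Let $v\in S$. Choose closed points $P_1,\ldots,P_r$ of $Y_{k_v}$ which generate $D_v(Y)$, and let $L_i$ be the residue field of $P_i$. By the Artin--Rees lemma there is an $n$ such that
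\[
\ell^nA_v(Y)\cap D_v(Y)\subset\ell D_v(Y).
\]
If $Q_i\in Y(L_i)$ is close enough to $P_i\in Y(L_i)$, then each of the finitely many elements of $\Br(Y_{k_v})[\ell^n]$ takes the same value at both points. So the associated zero-cycles have the same class modulo $\ell^nA_v(Y)$. By Nakayama's lemma the zero-cycles associated to $Q_1,\ldots,Q_r$ still generate $D_v(Y)$.

Fix $m$ so large that for each $v\in S$ some member of $|\cO_Y(m)|$ over $k_v$ passes through the chosen points $P_i$ and is smooth there. By the implicit function theorem this member has an open neighbourhood $\Omega_v$ such that every $X\in\Omega_v$ contains points $Q_i$ as above. For nice $X\in\Omega_v$ the map $D_v(X)\to D_v(Y)$ is surjective.

\medskip

\emph{Step} 2. Let $v\notin S$, and let $Y_0$ be the fibre of $\cY$ at $v$. Let $\Omega_v$ be the set of members of $|\cO_Y(m)|$ over $k_v$ whose reduction has a smooth connected open subscheme $U$ such that $\pi_1(U)\to\pi_1(Y_0)$ is surjective. This set is open. By Lemma \ref{bad}, applied to the embedding given by $\cO_Y(m)$, for all but finitely many $v$ it contains every member whose reduction is not in $\cZ$.

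It is also non-empty for every $v\notin S$. Indeed, let $g$ be a linear form over $\cO_v$ which does not vanish identically on $Y_0\cap\{h=0\}$. Then the divisor $hg^{m-1}=0$ lies in $\Omega_v$, with $U=Y_0\cap\{h=0,\ g\neq0\}$. Here the surjectivity on fundamental groups follows as in the proof of Lemma \ref{bad}.

We claim that $D_v(X)\to D_v(Y)$ is surjective for nice $X\in\Omega_v$. Let $\alpha\in\Br(Y_{k_v})\{\ell\}$ be orthogonal to all zero-cycles on $X_{k_v}$. By Pontryagin duality it suffices to show that $\alpha$ is orthogonal to all zero-cycles on $Y_{k_v}$. Since $\ell$ is invertible in $\cO_v$, purity \cite[\S3.7]{CTS} gives an exact sequence
\[
0\to\Br(\cY_{\cO_v})\{\ell\}\to\Br(Y_{k_v})\{\ell\}\to\H^1(Y_0,\Q_\ell/\Z_\ell).
\]
Let $\chi$ be the residue of $\alpha$. By Hensel's lemma, a closed point $x\in U$ lifts to a point of $X$ over the unramified extension of $k_v$ with residue field $\kappa(x)$. The invariant of $\alpha$ at this point is $\pm\chi(\Frob_x)$. Hence $\chi(\Frob_x)=0$ for all closed points $x\in U$. By Chebotarev's theorem $\chi$ vanishes on $U$, so $\chi=0$ by the choice of $U$. Thus $\alpha\in\Br(\cY_{\cO_v})$. Such a class vanishes at every closed point of $Y_{k_v}$, since $\cY$ is proper and the ring of integers of a local field has trivial Brauer group. This proves the claim.

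\medskip

\emph{Step} 3. By (D2), the members of $|\cO_Y(m)|$ over $k$ which lie in all $\Omega_v$ have positive lower density. Almost all members $X$ are nice and have the property that $\Br(Y)\to\Br(X)$ is surjective. This follows from Theorem \ref{main} if $\dim Y=3$, and from Remark \ref{high} if $\dim Y\geq4$. Hence some $X$ has all the required properties.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cycles}]
It suffices to find, for each prime $\ell$, a zero-cycle on $Y$ of degree prime to $\ell$. Call a nice variety $Z$ \emph{unobstructed at $\ell$} if there is a family $(\zeta_v)\in\prod_vD_v(Z)$, of degree $1$ at all finite places, such that $\sum_v\zeta_v(\alpha)=0$ for all $\alpha\in\Br(Z)\{\ell\}$.

By assumption $Y$ is unobstructed at $\ell$. This property passes to the divisor in Proposition \ref{cut}: we lift each $\zeta_v$, and use the surjectivity on Brauer groups. By induction on the dimension, $Y$ contains a nice surface $X$ which is unobstructed at $\ell$.

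Lift the corresponding classes $\zeta_v\in D_v(X)$ to $\CH'_0(X_{k_v})\otimes\Z_\ell$. The lifts define an element of the $\ell$-adic factor of the middle term of (E), and this element is orthogonal to $\Br(X)$. Since (E) is exact for $X$, it comes from an element of $\widehat{\CH_0(X)}$. The image of the latter in $\CH_0(X)/\ell$ is represented by a zero-cycle of degree congruent to $1$ modulo $\ell$. This is the required zero-cycle on $Y$.
\end{proof}

\end{document}
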